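\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\dv}{div}

\title{On the Chow group of zero-cycles of homogeneous spaces over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
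We study zero-cycles on smooth compactifications $X$ of homogeneous spaces of connected linear algebraic groups over a $p$-adic field.\\
J.-L. Colliot-Th\'el\`ene conjectured that the Chow group $A_0(X)$ of zero-cycles of degree zero is finite whenever $X$ is rationally connected. He proved the finiteness of its prime-to-$p$ part for compactifications of groups, and S. Saito and K. Sato extended this to rationally connected varieties. The $p$-primary part was left open.\\
We prove that $A_0(X)$ is finite for every homogeneous space, with no condition on the stabilizers, on the reduction, on $p$, or on the existence of a rational point. This covers the quotient of a linear representation by an arbitrary finite group.
\end{abstract}

\section*{Introduction}

In this paper we prove the finiteness conjecture for zero-cycles over $p$-adic fields for all homogeneous spaces of connected linear algebraic groups. The main tool is a ring which joins two local fields, and over which any two torsors under a finite $p$-group can be interpolated.

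Let $X$ be a smooth projective geometrically connected variety over a finite extension $K$ of $\mathbb Q_p$, and let $A_0(X)\subseteq\CH_0(X)$ be the kernel of the degree. If $X$ is geometrically rationally connected, then $A_0(X)$ has finite exponent, and J.-L. Colliot-Th\'el\`ene conjectured that it is finite (\cite{CT2}; see also \cite[\S 11]{CT3}). J. Koll\'ar \cite{Ko} showed that $X(L)$ has finitely many $R$-equivalence classes for each finite extension $L/K$. The difficulty is that a zero-cycle may involve any of the infinitely many fields $L$.

The conjecture is known for surfaces \cite{CT1}, for quadric fibrations over the line (see \cite{PS}, \cite{CT3}), and for varieties with good, separably rationally connected reduction \cite{KS}.

Colliot-Th\'el\`ene \cite{CT2} proved that for a compactification of a connected linear group the prime-to-$p$ part of $A_0(X)$ is finite. S. Saito and K. Sato \cite{SS} then proved that $A_0(X)/\lambda$ is finite for every prime $\lambda\neq p$ when $X$ has a quasi-semistable model; Gabber's alterations remove this hypothesis \cite{CT4}. These results say nothing about the $p$-primary part, where one faces wild ramification and the lack of regular models.\\

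Here we show that \emph{$A_0(X)$ is finite whenever $X$ is birational to a homogeneous space of a connected linear algebraic group} (Theorem \ref{main}). This supplies the $p$-primary part missing from \cite{CT2}, and it allows arbitrary stabilizers. The essential case is that of a finite, possibly non-commutative, $p$-group. We do not prove the conjecture for all rationally connected varieties.

The idea is the following. Given a very ramified point $x$, we choose an auxiliary point $y$ whose class is under control. We then construct a curve through $x$ and $y$, with a model on which $x+y$ is a Cartier divisor and whose special fibre has bounded multiplicities. On such a curve $x+y$ can be moved to points of bounded ramification.\\

In the first section we show, for any $X$, that after localizing at $p$ the points of bounded ramification are combinations of points of bounded degree. The moving argument is close to those of \cite{GLL}, and the use of the Weil bounds is modelled on Deligne's finiteness argument for local systems \cite{EK}.

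In the second section we construct the ring joining two local fields and compute enough of its cohomology to interpolate torsors (Theorem \ref{join}). This is the main new step.

In the third section we treat torsors under simply connected groups over the fraction field of this ring, by means of Kato's Hasse principle and the known cases of Serre's Conjecture II. This section is not needed for homogeneous spaces of $GL_n$ or $SL_n$.

In the fourth section we prove the finiteness theorem. The reduction to finite stabilizers adapts arguments of \cite{CGR} and \cite{LA}. The passage to a Sylow subgroup was used for zero-cycles over number fields by Y. Harpaz and O. Wittenberg \cite{HW}, and the two reductions are combined in \cite{LW}.

\section{Zero-cycles of bounded ramification}

Throughout, $K$ is a finite extension of $\mathbb Q_p$, with ring of integers $O$, uniformizer $\pi$ and residue field $k$. We write $K_n$, $O_n$, $k_n$ for the unramified extension of degree $n$, its ring of integers and its residue field.

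For a finite extension $L/K$ and $x\in X(L)$, we let $[x]\in\CH_0(X)$ be the push-forward of the class of $\Spec L$. Enlarging $L$ multiplies $[x]$ by the degree of the enlargement. We put $\CH_0(X)_{(p)}=\CH_0(X)\otimes\Z_{(p)}$, and we denote by $\CH_0(X)_{\leq d}$ the $\Z_{(p)}$-submodule generated by the $[x]$ for which $L/K$ has ramification index at most $d$.\\

By a \emph{model} we mean an integral normal scheme $\cC$, projective and flat over $O$, of relative dimension one. We write $C$ for its generic fibre. Since $O$ is henselian, any proper subset of the components of the special fibre can be contracted, and the result is again a model \cite[6.7, Proposition 4]{BLR}.

\begin{lemma}\label{move}
Suppose that all components of the special fibre of $\cC$ have multiplicity at most $d$. Then every class in the image of $\Pic(\cC)\to\Pic(C)$ is an integral combination of closed points of ramification index at most $d$.
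\end{lemma}

\begin{proof}
Let $Y$ be the reduced special fibre, $\mathcal I$ its ideal sheaf, and $Y^\circ$ the dense open set where $Y$ is smooth and is a Cartier divisor on $\cC$. At a closed point of $Y^\circ$ the scheme $\cC$ is regular, with parameters $h,z$, where $h$ defines $Y$ and $\pi$ is a unit times $h^m$ for some $m\leq d$. The equation $z=0$ defines there a horizontal prime divisor, which is the spectrum of a discrete valuation ring with uniformizer $h$. We call such a divisor \emph{transversal}. Its ramification index is $m$.

Let $\mathcal L\in\Pic(\cC)$. Its restriction to $Y$ is represented by a divisor supported in $Y^\circ$. After twisting by transversal divisors we may therefore assume that $\mathcal L|_Y$ is trivial.

Let $H$ be a sum of transversal divisors through distinct points, with many points on each component of $Y$. Then $H^1(\cC,\mathcal I\mathcal L(H))=0$. Indeed, by Nakayama's lemma this can be checked modulo $\pi$, where it follows from Riemann--Roch after filtering by sheaves on the components of $Y$. Hence the canonical section of $\mathcal O(H)|_Y\simeq\mathcal L(H)|_Y$ lifts to a section of $\mathcal L(H)$. Its divisor $H'$ meets $Y$ in the reduced scheme $H\cap Y$, so it is a sum of transversal divisors. Finally $\mathcal L\simeq\mathcal O(H'-H)$.
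\end{proof}

\begin{lemma}\label{weil}
Let $g\geq1$. Suppose that the special fibre of $\cC$ is geometrically integral, that $C$ has genus at most $g$, and that $q=|k|\geq16g^2$. Then every class in the image of $\Pic(\cC)\to\Pic(C)$ is an integral combination of $K$-points.
\end{lemma}

\begin{proof}
We keep the notation of the last proof; now $Y$ is the special fibre and $Y^\circ$ is its smooth locus. Let $\tilde g$ be the genus of the normalization $\tilde Y$, let $\tilde g+\delta\leq g$ be the arithmetic genus of $Y$, and let $\mathfrak c$ be the conductor. Then $\deg\mathfrak c\leq2\delta$ \cite[IV.11]{Se}, so the Weil bound gives
\[
|Y^\circ(k)|\geq q+1-2\tilde g\sqrt q-2\delta>2g\sqrt q .
\]

We claim that $Y^\circ(k)$ generates $\Pic(Y)$. If not, some character of finite order of $\Pic(Y)$ is trivial on $Y^\circ(k)$ and non-trivial in degree zero. It is a ray class character of $\tilde Y$ modulo $\mathfrak c$. Its $L$-function over $Y^\circ$ is a polynomial of degree at most $2\tilde g-2+\deg\mathfrak c$, whose inverse roots have absolute value at most $\sqrt q$. This gives $|Y^\circ(k)|\leq2g\sqrt q$, a contradiction.

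We can thus make $\mathcal L|_Y$ trivial by twisting with sections of $\cC\to\Spec O$. For $H$ we can take a sum of $2g$ sections through distinct points, since then $H^1(Y,\mathcal O(H)|_Y)=0$, while $\mathcal I=(\pi)$. The divisor $H'$ is then a sum of sections as well.
\end{proof}

For the rest of this section $X$ is any smooth projective geometrically connected $K$-variety, of dimension $m\geq1$.

\begin{lemma}\label{lower}
There are an integer $R\geq1$ and a function $n(a)$ with the following property. If $a\geq1$, $n\geq n(a)$ and $\gcd(an,R)$ divides $n$, then the class of any $x\in X(K_{an})$ is an integral combination of classes of points of $X(K_n)$.
\end{lemma}

\begin{proof}
By N\'eron smoothening \cite[3.1, Theorem 3]{BLR} there is a smooth $O$-scheme of finite type with generic fibre $X$, to which all unramified points of $X$ extend. Cover its special fibre by finitely many affine open sets $\mathcal U$, each with connected special fibre and with an \'etale map $\varphi:\mathcal U\to\mathbb A^m_O$. Let $R$ be a common multiple of the degrees of the constant fields of these special fibres.

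The point $x$ lies in some $\mathcal U(O_{an})$. The corresponding degree divides $\gcd(an,R)$, hence $n$. So the component $\mathcal V$ of $\mathcal U\otimes k_n$ through which $x$ passes is geometrically irreducible. We base change to $O_n$ and remove the other components.

Write $O_{an}=O_n[\theta]$, let $P(T)$ be the minimal polynomial of $\theta$, and write $\varphi(x)=f_0(\theta)$ with $f_0\in O_n[T]^m$ of degree less than $a$. For $\alpha,\beta\in O_n^m$ put $f=f_0+(\alpha+\beta T)P$, and let
\[
\mathcal D=\mathbb A^1\times_{f,\,\mathbb A^m,\,\varphi}\mathcal U .
\]
This scheme is \'etale over $\mathbb A^1_{O_n}$ and contains the point $(\theta,x)$.

Where $P\neq0$, the special fibre of $\mathcal D$ is the inverse image of the graph of $\alpha+\beta T$ under the \'etale map
\[
\{P\neq0\}\times\mathcal V\longrightarrow\mathbb A^{1+m},\qquad (T,v)\longmapsto\Bigl(T,\frac{\varphi(v)-f_0(T)}{P(T)}\Bigr).
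\]
By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo} this inverse image is geometrically irreducible for general $(\alpha,\beta)$ modulo $\pi$. Then so is the whole special fibre, in which it is dense.

Over $\bar k$, the set of $(f_0,P,\alpha,\beta)$ for which irreducibility fails is constructible, and it does not depend on $n$. Hence for each $(f_0,P)$ the bad pairs $(\alpha,\beta)$ lie on a hypersurface whose degree is bounded in terms of $a$. So there is a good pair over $k_n$ as soon as $n$ is large in terms of $a$. Likewise the generic fibres of the schemes $\mathcal D$ belong to a family of finite type over $K$ depending only on $a$, so the genera of their components are bounded in terms of $a$.

Replace $\mathcal D$ by the connected component containing its special fibre. Compactify it to a model, and contract the new components of the special fibre. We get a model $\cC\supseteq\mathcal D$ whose special fibre is geometrically irreducible and generically smooth. It has no embedded points, since $\cC$ is normal, so it is geometrically integral. The point $(\theta,x)$ is a Cartier divisor on $\cC$. For $n$ large we apply Lemma \ref{weil} over $K_n$ and push forward along $C\to X$.
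\end{proof}

We can now bound the degree in terms of the ramification.

\begin{proposition}\label{bounded}
For every $d$ there is an $N$ such that $\CH_0(X)_{\leq d}$ is contained in the $\Z_{(p)}$-span of the closed points of degree at most $N$.
\end{proposition}

\begin{proof}
Suppose first that $d=1$. Write $R=p^rR'$ with $p\nmid R'$. Choose a prime $\lambda\nmid pR$ and an integer $i_0$ with $\lambda^{i_0}\geq n(\lambda)$. Given $x\in X(K_n)$, put
\[
j=\min(v_p(n),r),\qquad a=n/p^j,\qquad n_i=p^jR'\lambda^i .
\]
Then $\gcd(an_i,R)=\gcd(\lambda n_i,R)=p^jR'$, which divides $n_i$. Since $K_{an_i}/K_n$ has degree prime to $p$, Lemma \ref{lower} shows that $[x]$ lies in the $\Z_{(p)}$-span of $X(K_{n_i})$ for all large $i$. The same lemma, applied with $\lambda$ in place of $a$, lets us pass from $i+1$ to $i$ whenever $i\geq i_0$. So we can take $N=R\lambda^{i_0}$.

In general, for each $e\leq d$ let $X_e\to\operatorname{Sym}^eX$ be a projective resolution which is an isomorphism over the smooth locus. The universal cycle gives a correspondence from $X_e$ to $X$, finite of degree $e$ over $X_e$. It sends a point of degree at most $N$ to a combination of points of degree at most $eN$. A closed point $x\in X$ with ramification index $e$ and residue degree $n$ defines a closed point of degree $e$ of $X_{K_n}$, hence a point of $X_e(K_n)$ whose class is sent to $[x]$. We conclude by applying the case $d=1$ to the varieties $X_e$.
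\end{proof}

\section{Joining two local fields}

In this section we fix positive integers $a,b,d$ and totally ramified extensions $L$ and $L'$ of $K$, of degrees $da$ and $db$, with uniformizers $u_0$ and $w_0$. We assume that
\begin{itemize}
\item[(H1)] $\ell=a+b$ is a prime different from $p$, and $\mu_{p\ell}\subseteq K$;
\item[(H2)] the units $\pi/u_0^{da}$ and $\pi/w_0^{db}$ have the same residue in $k$.
\end{itemize}
By (H2) these units can be written as $\gamma+u_0f_1(u_0)$ and $\gamma+w_0f_2(w_0)$, with $\gamma\in O^*$ and $f_1,f_2\in O[T]$. Put
\[
\varepsilon=\gamma+uf_1(u)+wf_2(w),\qquad h=u^a+w^b,\qquad t=uw,
\]
and let $A_0$ be the henselization of $O[u,w]/(\pi-\varepsilon h^d)$ at $(\pi,u,w)$. It is a regular local ring of dimension two, with parameters $u,w$. The ring $A_0/(w)$ is a discrete valuation ring which maps onto $O_L$, so $A_0/(w)=O_L$. Likewise $A_0/(u)=O_{L'}$.

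A superscript $\mathrm h$ will denote henselization at the origin. Since $\gcd(a,b)=1$, the ring $A_0/(h)=k[u,w]^{\mathrm h}/(u^a+w^b)$ is a domain. Its normalization is $k[z]^{\mathrm h}$, where $u=\pm z^b$ and $w=\mp z^a$. Thus $t=-z^\ell$, and by (H1) the field $\kappa=\Frac(A_0/(h))$ is a cyclic totally ramified extension of degree $\ell$ of $M_0=\Frac(k[t]^{\mathrm h})$.\\

We now make a base change in the variable $t$, using a Frobenius lift as in Neukirch's treatment of class field theory. Choose an $M_0$-automorphism $\sigma$ of an algebraic closure of $M_0$ which induces the Frobenius on $\bar k$ and a generator of $\Gal(\kappa/M_0)$. Let $M$ be its fixed field. Then $M$ is perfect, it has residue field $k$, and its algebraic closure is $M\bar k$. In particular its value group is divisible. Moreover $\kappa\otimes_{M_0}M$ is a field, necessarily equal to $Mk_\ell$.

Write $M$ as an increasing union of finite extensions $M_i$ of $M_0$. Each $M_i$ is the henselization of a global function field at a place of degree one. So its valuation ring is $k[s_i]^{\mathrm h}$ for any uniformizer $s_i$; we take $s_0=t$. We have $s_i=s_{i+1}^{m_i}\bar\eta_i$ for some integer $m_i\geq1$ and some unit $\bar\eta_i$. Put $S_i=O[s_i]^{\mathrm h}$, lift $\bar\eta_i$ to a unit $\eta_i\in S_{i+1}$, and map $S_i$ to $S_{i+1}$ by $s_i\mapsto s_{i+1}^{m_i}\eta_i$. These maps are henselizations of quasi-finite maps of regular schemes of dimension two, so they are finite and flat. We define
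\[
A_i=A_0\otimes_{S_0}S_i,\qquad \Lambda_i=A_i[1/\pi],\qquad \Lambda=\varinjlim\Lambda_i .
\]

Fix $i$, and write $A=A_i$, $s=s_i$ and $n=n_i=m_0\cdots m_{i-1}$. Note that every positive integer divides $n_i$ for $i$ large. The ring $A$ is henselian local of dimension two, its maximal ideal is $(u,w,s)$, and
\[
uw=\eta s^n
\]
for a unit $\eta$. The ring $A/(h)$ is free over $k[s]^{\mathrm h}$, with generic fibre the field $\kappa\otimes_{M_0}M_i$. Hence \emph{the ideal $(h)$ is prime, and $\pi=\varepsilon h^d$}. We also have $A/(s)=A_0/(uw)$, so the ideals $\fp=(w,s)$ and $\fq=(u,s)$ are prime, with quotients $O_L$ and $O_{L'}$. These quotient maps are compatible as $i$ varies, and they give maps $\Lambda\to L$ and $\Lambda\to L'$.

\begin{lemma}\label{toric}
The ring $A$ is a normal domain. If $U$ is its punctured spectrum, then $\Pic(U)$ is generated by $\fp$, and $\Br(U)$ is cyclic.
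\end{lemma}

\begin{proof}
Map $\Z[\tilde u^n,\tilde w^n,\tilde u\tilde w]$ to $A$ by sending the three generators to $u/\eta$, $w$, $s$. Let $B$ be the base change of $\Z[\tilde u,\tilde w]$ along this map. It is a finite $A$-algebra, graded by $\Z/n$ with $\deg\tilde u=1$ and $\deg\tilde w=-1$, and $B_0=A$. It is local of dimension two with maximal ideal $\mathfrak n=(\tilde u,\tilde w)$, hence regular. So its direct summand $A$ is a normal domain. Over $U$ the map $\Spec B\to\Spec A$ is a $\mu_n$-torsor.

Reflexive $B$-modules are free, so vector bundles on $U$ correspond to graded $B$-modules which are free of finite rank. Those of rank one are the shifts of $B$. Hence $\Pic(U)$ is finite cyclic, generated by $B_1\simeq\tilde wB_1=\fp$. The same holds for the strict henselization $A^{\mathrm{sh}}$ and its punctured spectrum $U^{\mathrm{sh}}$.

We claim that $\Br(U^{\mathrm{sh}})=0$. An Azumaya algebra on $U^{\mathrm{sh}}$ gives a graded algebra $D$, free over $B^{\mathrm{sh}}$. It is Azumaya in codimension one, hence everywhere. The grading of the matrix algebra $D/\mathfrak nD$ is given by a homomorphism $\mu_n\to PGL_r$ over $\bar k$. Since $\mu_n$ carries no non-trivial alternating pairing, a central extension of $\mu_n$ by $\mathbb G_m$ is commutative, hence diagonalizable. So $D/\mathfrak nD$ contains an idempotent of rank one and degree zero. It lifts to an idempotent of $D_0$, because $D_0$ is finite over the henselian ring $A^{\mathrm{sh}}$. An Azumaya algebra with an idempotent of rank one is split, and the claim follows.

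Finally $H^2(k,(A^{\mathrm{sh}})^*)=\Br(A)=\Br(k)=0$. So the Hochschild--Serre spectral sequence embeds $\Br(U)$ in the cyclic group $H^1(k,\Pic(U^{\mathrm{sh}}))$.
\end{proof}

In particular each $\Lambda_i$ is a Dedekind domain, and on $U$ we have
\[
\dv(s)=\fp+\fq,\qquad\dv(w)=n\fp,\qquad\dv(u)=n\fq .
\]
We let $F$ be the fraction field of $\Lambda$.

\begin{theorem}\label{join}
The restriction map
\[
H^r(\Lambda,\Z/p)\longrightarrow H^r(L,\Z/p)\times H^r(L',\Z/p)
\]
is surjective for $r=1$ and injective for $r=2$.
\end{theorem}

\begin{proof}
We identify $\Z/p$ with $\mu_p$, and we only consider indices $i$ with $p\mid n_i$.

Let $r=1$. The units of $A_0$ map onto the pairs of units of $O_L$ and $O_{L'}$ with equal residues. Since $k^*$ is $p$-divisible, they give all pairs of units modulo $p$-th powers. It remains to obtain all pairs of valuations modulo $p$. The unit $h$ of $\Lambda$ gives $(a,b)$. The divisor of $u$ is divisible by $p$, so $u$ also defines a class in $H^1(\Lambda,\mu_p)$. This class is $u_0$ at $\fp$. At $\fq$ it is a unit times $w_0^{-1}$, because $u=\eta s^n/w$. So $u$ gives $(1,-1)$. These two vectors span $(\Z/p)^2$, since $a+b=\ell$ is prime to $p$.\\

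Let $r=2$. The group $\Pic(\Lambda_i)$ is generated by $\fp$, which pulls back to $m_i\fp$ on $\Lambda_{i+1}$. Thus $\Pic(\Lambda)/p=0$, and $H^2(\Lambda,\mu_p)=\Br(\Lambda)[p]$. Let $\chi$ generate $H^1(k,\Z/p)$, and view it as an unramified character of $K$. We claim that $\Br(\Lambda)[p]$ is generated by the cyclic algebras $(\chi,h)$ and $(\chi,u)$.

The union $W$ of the local rings $(A_i)_{(h)}$ is a discrete valuation ring of $F$, with uniformizer $h$ and residue field $Mk_\ell$. This residue field is perfect, so we have an exact sequence \cite[\S 3.6]{CS}
\[
0\longrightarrow\Br(W)\longrightarrow\Br(F)\longrightarrow H^1(Mk_\ell,\mathbb Q/\Z).
\]
The algebraic closure of $Mk_\ell$ is $M\bar k$, and $\ell\neq p$. Hence $H^1(Mk_\ell,\Z/p)$ is generated by $\chi$, which is the residue of $(\chi,h)$ up to sign.

Given $\beta\in\Br(\Lambda)[p]$, we can therefore subtract a multiple of $(\chi,h)$ and assume that $\beta\in\Br(W)$. For $i$ large, $\beta$ then comes from a $p$-torsion class over $\Frac(A_i)$ which is unramified at every point of the Dedekind scheme $U$, that is, from $\Br(U)[p]$. By Lemma \ref{toric} this group has order at most $p$. It contains $(\chi,u)$, which is non-zero at $\fp$. This proves the claim.

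With a suitable normalization of $\chi$, the invariants of $j(\chi,h)+j'(\chi,u)$ over $L$ and $L'$ are $(ja+j')/p$ and $(jb-j')/p$. If both vanish, then $p$ divides $j\ell$, so $j\equiv j'\equiv0\pmod p$.
\end{proof}

\begin{corollary}\label{interpolate}
Let $E\to\Gamma$ be a surjection of finite $p$-groups, and let $\mathcal T$ be a $\Gamma$-torsor over $K$. Given lifts of $\mathcal T_L$ and $\mathcal T_{L'}$ to $E$-torsors, there is a lift of $\mathcal T_\Lambda$ to an $E$-torsor whose restrictions are isomorphic to the given ones, as lifts.
\end{corollary}

\begin{proof}
We allow $\mathcal T$ to be any $\Gamma$-torsor over $\Lambda$. The map $E\to\Gamma$ is a composite of central extensions by $\Z/p$, so by induction we may assume that it is one of them. The obstruction to lifting $\mathcal T$ lies in $H^2(\Lambda,\Z/p)$. It vanishes over $L$ and $L'$, so it vanishes. The isomorphism classes of lifts form a torsor under $H^1(-,\Z/p)$, over $\Lambda$ as well as over $L$ and $L'$. So we can twist any lift to give it the required restrictions.
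\end{proof}

We will have to descend to algebraic curves. By construction $A_i$ is the henselization of a local ring essentially of finite type over $O$. It is thus a filtered union of such rings $A'$, each with henselization $A_i$. We call $A'$ an \emph{approximation} of $A_i$, and we always assume that it contains $u,w,s,\eta$. It is the local ring at a closed point $P$ of a model $\cC$. Only one component of the special fibre passes through $P$, namely $h=0$, and it has multiplicity $d$. The quotients of $A'$ by $(w,s)$ and $(u,s)$ are finite over $O$, so they are still $O_L$ and $O_{L'}$.

\section{Torsors under simply connected groups}

We keep the notation of the previous section, and we begin by bounding the cohomological dimension of $F$.

Let $F_1$ be a function field in one variable over $K$, and let $\lambda$ be any prime. By a \emph{flag} of $F_1$ we mean a valuation of rank two, with value group $\Z^2$ and finite residue field, whose ring contains $O$. Its completion is a two-dimensional local field. Starting from a regular model and blowing up closed points, we can realize any flag by a regular prime divisor together with a closed point on it. We use the following results of K. Kato (\cite{Ka1} and \cite[Proposition 5.2]{Ka2}), which include the case $\lambda=p$.
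\begin{itemize}
\item[(K1)] A class $\xi\in H^3(F_1,\mu_\lambda^{\otimes2})$ has an invariant $\inv_v(\xi)\in\Z/\lambda$ at each flag $v$. It is the local invariant of the residue of $\xi$ along the prime divisor. Restriction to a finite extension multiplies it by the local degree.
\item[(K2)] On a regular model, the invariants of the flags of that model through a given closed point add up to zero. If all invariants vanish, then $\xi=0$.
\end{itemize}
Let us call a flag \emph{marked} if $\inv_v(\xi)\neq0$.

\begin{lemma}\label{marked}
The marked flags have only finitely many centres on any model. For each $f\in F_1^*$ there is an $r\geq1$ such that, for every marked flag $v$, the value $v(f)$ is either zero or not divisible by $\lambda^r$.
\end{lemma}

\begin{proof}
Choose a regular model dominating the given one, with a strict normal crossings divisor $\Delta$ which contains the special fibre, the support of $\dv(f)$, and all prime divisors along which $\xi$ has a non-zero residue. Blow up closed points finitely many times, and let $\Delta'$ be the total transform of $\Delta$.

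By (K2) the marked flags of the new model lie at nodes of $\Delta'$, and at such a node both flags are marked. So we can speak of marked edges in the dual graph of $\Delta'$. By the reciprocity law for global fields, no vertical component meets exactly one marked edge.

The dual graph of $\Delta'$ is obtained from that of $\Delta$ by subdividing edges and attaching trees of vertical components. Working inwards from the leaves, we see that these trees contain no marked edge. Hence every marked flag $v$ is centred at a node of $\Delta$, and is obtained by blowing up nodes only. The values of the local equations $z_1,z_2$ of the two branches of $\Delta$ then form a basis of the value group of $v$. At each of the finitely many nodes of $\Delta$, the function $f$ is a unit times a monomial in $z_1,z_2$. Both assertions follow.
\end{proof}

\begin{proposition}\label{cd}
The field $F$ has cohomological dimension at most $2$.
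\end{proposition}

\begin{proof}
It suffices to show that $H^3(F',\mu_\lambda^{\otimes2})=0$ for every prime $\lambda$ and every finite extension $F'/F$. A class in this group comes from a class $\xi$ over a function field in one variable $F_1\subseteq F'$ containing $t$. We kill $\xi$ inside $F'$ in two steps.

Apply Lemma \ref{marked} to $f=t$, and choose $i$ with $\lambda^r\mid n_i$. Let $A'=\mathcal O_{\cC,P}$ be an approximation of $A_i$, and put $F_2=F_1\cdot\Frac(A')$. If a flag of $F_2$ dominates $A'$, then the value of $t=\eta s^{n_i}$ is non-zero and divisible by $\lambda^r$. So either its restriction to $F_1$ is not marked, or its ramification index over $F_1$ is divisible by $\lambda$. By (K1), no flag of $F_2$ which dominates $A'$ is marked.

The marked flags of $F_2$ therefore have their centres on $\cC$ in a finite set $\Sigma$ of closed points, with $P\notin\Sigma$. Choose a non-zero function $f\in\Frac(A')$ such that $f$ is regular and vanishes at $P$, while $1/f$ is regular and vanishes at every point of $\Sigma$. Let $r$ be given by Lemma \ref{marked} for $F_2$ and $f$. By Hensel's lemma there is a $z\in A_i$ with $z^{\lambda^r}-z=f$. If a flag $v$ of $F_2(z)$ lies over a marked flag, then $v(f)<0$, so $v(f)=\lambda^rv(z)$. Its ramification index over $F_2$ is thus divisible by $\lambda$. Hence $F_2(z)$ has no marked flags, and $\xi$ vanishes there by (K2).
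\end{proof}

Let $G$ be an absolutely almost simple, simply connected group over a field of characteristic zero and cohomological dimension at most $2$. We recall the following cases of Serre's Conjecture II (\cite{BP}, \cite{Gi1}, \cite{Ch}; see the survey \cite{Gi2}).
\begin{itemize}
\item[(S1)] Every $G$-torsor is trivial if $G$ is classical and not trialitarian, or quasi-split and not of type $E_8$, or of type $E_6$ with Tits algebra of index at most $3$, or of type $E_7$ with Tits algebra of index at most $4$.
\item[(S2)] If $G$ is split of type $E_8$, then a $G$-torsor which is split by a cyclic extension of degree $2$, $3$ or $5$ is trivial.
\end{itemize}
Over a $p$-adic field, every such group is of one of the kinds in (S1), or is split of type $E_8$ \cite{Kn}. The way we use (S2) below comes from \cite{CGP}.

\begin{corollary}\label{sc}
Let $G$ be a semisimple simply connected $K$-group. There is an integer $c$, depending only on $p$ and $G_{\bar K}$, with the following property. Every $G$-torsor over $F$ which is split by a finite Galois $p$-extension has a point over an extension of $F$ of degree prime to $p$ and at most $c$.
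\end{corollary}

\begin{proof}
The group $G$ is a product of Weil restrictions of absolutely almost simple groups. Accordingly the torsor is a product of Weil restrictions of torsors over finite extensions of $F$. By Proposition \ref{cd} and (S1), the factors which are not of type $E_8$ are trivial. If $p\leq5$, the remaining factors are split by a tower of cyclic extensions of degree $p$. Applying (S2) from the top of the tower downwards, we find that they are trivial too.

Let $p\geq7$. Every $E_8$-torsor is split by an extension whose degree has no prime factors other than $2,3,5$ \cite{Ti}. Apply this to the generic fibre of a versal torsor over $\mathbb Q$ and spread out. We get an integer $N$ prime to $p$ such that every $E_8$-torsor over a field of characteristic zero has a point in an \'etale algebra of degree $N$. Taking Weil restrictions and products, our torsor has a point in an \'etale $F$-algebra of degree $c=N^m$, where $m$ is the number of factors of type $E_8$ in $G_{\bar K}$. One of the factors of this algebra has degree prime to $p$.
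\end{proof}

\section{The Chow group of a homogeneous space}

Let $V$ be a homogeneous space of a connected linear $K$-group $G$, and let $X$ be a smooth projective compactification of $V$. Then $X$ is geometrically unirational, hence rationally connected. By \cite{Ko}, for each finite extension $L/K$ the $R$-equivalence classes in $X(L)$ are open and finite in number. Since $V(L)$ is dense in $X(L)$, it follows that the points of $V$ generate $\CH_0(X)$.

By the Levi decomposition, $G$ is a quotient of a group $G^{\mathrm u}\rtimes(G^{\mathrm{sc}}\times T)$, where $G^{\mathrm u}$ is unipotent, $G^{\mathrm{sc}}$ is semisimple simply connected, and $T$ is a quasi-trivial torus. We replace $G$ by this group. Then a $G$-torsor over a field is trivial as soon as the induced $G^{\mathrm{sc}}$-torsor is. For every finite extension $L/K$ we have $H^1(L,G)=1$ by \cite{Kn}, and $G(L)$ is a single $R$-equivalence class by \cite[\S 18]{Vo} (see also \cite{CGP}).

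Let us now simplify the stabilizers. We write $\cG=[V/G]$, which is a gerbe over $K$.

\begin{lemma}\label{finite}
There are a homogeneous space $V'$ of $G$ with finite stabilizers and an equivariant map $V'\to V$ which is surjective on $L$-points for every finite extension $L/K$.
\end{lemma}

\begin{proof}
It suffices to find a gerbe $\cG'$ with finite automorphism groups and a representable map $\cG'\to\cG$ whose fibre over any $L$-point has an $L$-point. We then take $V'=V\times_\cG\cG'$.

We first replace $\cG$ by the gerbe of pairs formed by an object of $\cG$ and a maximal torus of its automorphism group. This is allowed, because maximal tori exist over any field. The identity component $N$ of the automorphism group is now solvable, and we argue by induction on its dimension.

If $N\neq1$, then $N$ has a non-trivial characteristic quotient $Q$ which is a torus or a vector group. Dividing the automorphism groups first by $\ker(N\to Q)$ and then by $Q$, we get maps $\cG\to\cG_1\to\cW$. Here $\cW$ has finite automorphism groups, and $\cG_1\to\cW$ is a gerbe banded by a form of $Q$ over $\cW$, which we still call $Q$. Its class lies in $H^2(\cW,Q)$. This is a cohomology group of the profinite fundamental group of $\cW$, so it is torsion. As $Q$ is divisible, $\cG_1$ is induced by a $Q[n]$-gerbe $\cW_n\to\cW$ for some $n$.

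The map $\cW_n\to\cG_1$ is a torsor under $Q/Q[n]\simeq Q$. Replacing $\cW_n$ by the induced $Q[nm]$-gerbe $\cW_{nm}$ multiplies the class of this torsor by $m$. If $Q$ is a torus, let $m$ be the order of its splitting group over $\cW$; if it is a vector group, let $m=1$. In both cases $m$ kills $H^1(L,Q)$ at every $L$-point of $\cW$. So the fibres of $\cW_{nm}\to\cG_1$ over $L$-points have $L$-points. We can thus replace $\cG$ by $\cG\times_{\cG_1}\cW_{nm}$, for which $N$ has smaller dimension.
\end{proof}

Suppose that the stabilizers are finite. The fundamental group of $\cG$ is then of the form $E\times_\Gamma\Gal(\bar K/K)$. Here $\Gamma=\Gal(K'/K)$ for a finite Galois extension $K'$ containing $\mu_p$, and $E\to\Gamma$ is a surjection of finite groups. In other words, $\cG$ is the gerbe of lifts of the $\Gamma$-torsor $\Spec K'$ to an $E$-torsor.

A Sylow $p$-subgroup of $E$ defines a finite \'etale cover of $\cG$, hence of $V$, of degree prime to $p$. This cover is a homogeneous space of $G$ over the fixed field of a Sylow $p$-subgroup of $\Gamma$, and that field contains $\mu_p$. We are thus led to the following case.

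\begin{proposition}\label{pgroup}
Suppose that $E$ is a $p$-group and that $\mu_p\subseteq K$. Then $\CH_0(X)_{(p)}=\CH_0(X)_{\leq D}$ for some $D$.
\end{proposition}

\begin{proof}
To a closed point of $V$ with ramification index $e$ and residue degree $f$ we attach the pair $(v_p(e),v_p(f))$. A subset of $\mathbb N^2$ has finitely many minimal elements. Choose closed points $y_1,\dots,y_r$ realizing the minimal pairs, and let $d_0$ be the largest of their ramification indices. Let $c$ be given by Corollary \ref{sc} for $G^{\mathrm{sc}}$. We will show that $D=cd_0$ works.

Let $x\in V(L)$. We are free to replace $L$ by any extension of degree prime to $p$.\\

\emph{The auxiliary point.} Choose a $y_j$ whose pair is at most that of $L$, and let $d$ be its ramification index. After enlarging $L$, we may assume that $L/K$ has ramification index $da$ for some integer $a$, and that its residue degree is divisible by that of $y_j$.

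We make two further unramified enlargements. Let $q$ be the order of the residue field of $L$. The numbers $(q^m-1)/(q-1)$, for primes $m\neq p$, are pairwise coprime and prime to $p$. So one of them has a prime factor $\ell>a$, and we may assume that $\mu_\ell\subseteq L$. Put $b=\ell-a$.

Let $K_f$ be the maximal unramified subextension of $L/K$, and let $L_0$ be a compositum of $K_f$ and $K(y_j)$. It is totally ramified of degree $d$ over $K_f$. Let $u_0$ and $\varpi$ be uniformizers of $L$ and $L_0$. By Kummer theory, any element of a finite field of characteristic $p$ becomes a $d$-th power in an extension of degree prime to $p$. So after enlarging $K_f$ and multiplying $\varpi$ by a unit, we may assume that $\pi/u_0^{da}$ and $\pi/\varpi^d$ have the same residue.

Put $w_0=\varpi^{1/b}$ and $L'=L_0(w_0)$, and let $y\in V(L')$ be the point defined by $y_j$. Its class is a multiple of $[y_j]$, so it suffices to prove that $[x]+[y]\in\CH_0(X)_{\leq cd}$. For this we may replace $K$ by $K_f$ and push forward afterwards. Then (H1) and (H2) hold.\\

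\emph{The curve.} The points $x$ and $y$ define objects of $\cG(L)$ and $\cG(L')$. By Corollary \ref{interpolate} they are the restrictions of a map $\rho:\Spec\Lambda\to\cG$. Then $Z=\Spec\Lambda\times_\cG V$ is a $G$-torsor over $\Lambda$, with an equivariant map $\psi:Z\to V$. Its fibres at $\fp$ and $\fq$ contain rational points which map to $x$ and $y$.

The $E$-torsor given by $\rho$ is split by a finite Galois $p$-extension of $F$. Over this extension $\rho$ comes from a point of $\cG$ over a $p$-adic field, so $Z$ becomes trivial. By Corollary \ref{sc}, $Z$ has a point $\zeta$ over an extension of $F$ of degree $\delta\leq c$, with $p\nmid\delta$.

All these data descend to an approximation $A'=\mathcal O_{\cC,P}$ of some $A_i$. Thus $Z$ is now a torsor over a neighbourhood of the closed points $\fp,\fq$ of $C$, and we have a finite map of smooth projective curves $C'\to C$ of degree $\delta$, with a rational map $\zeta:C'\dashrightarrow Z$ over $C$. The composite $\psi\zeta$ extends to a morphism $\varphi:C'\to X$.

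Contract the components of the special fibre of $\cC$ which do not pass through $P$. The special fibre becomes irreducible, of multiplicity $d$. The closure of $\fp+\fq$ meets it only at $P$, where it is defined by $s$, so it is a Cartier divisor. In the normalization of $\cC$ in $K(C')$, all components of the special fibre have multiplicity at most $\delta d$. Let $H$ be the pull-back of $\fp+\fq$ to $C'$. By Lemma \ref{move} we get
\[
\varphi_*H\in\CH_0(X)_{\leq cd}.
\]

\emph{The class of $\varphi_*H$.} Let $Q\in C'$ lie over $\fp$, and let $L_Q\supseteq L$ be its residue field. We claim that $\varphi(Q)$ is $R$-equivalent to $x$ in $X(L_Q)$.

Let $z\in Z(L)$ be a point over $\fp$ with $\psi(z)=x$. Take a point $Q'\in C'(L_Q)$ close to $Q$ at which $\zeta$ is defined. Since $Z\to C$ is smooth, the implicit function theorem gives a point $z'\in Z(L_Q)$ close to $z$ and in the same fibre as $\zeta(Q')$. Then $\psi(z')$ and $\varphi(Q')$ lie in one $G(L_Q)$-orbit, so they are $R$-equivalent. They are close to $x$ and to $\varphi(Q)$ respectively. Since the $R$-equivalence classes are open, the claim follows.

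The same holds for the points over $\fq$, with $y$ in place of $x$. Therefore $\varphi_*H=\delta([x]+[y])$, and $\delta$ is invertible in $\Z_{(p)}$.
\end{proof}

Putting everything together, we obtain our main result.

\begin{theorem}\label{main}
Let $K$ be a finite extension of $\mathbb Q_p$, and let $X$ be a smooth projective $K$-variety which is birational to a homogeneous space of a connected linear algebraic group. Then $A_0(X)$ is finite, and $\CH_0(X)$ is finitely generated.
\end{theorem}

\begin{proof}
The group $\CH_0$ is a birational invariant \cite[16.1.11]{Fu}, so we may assume that $X$ compactifies a homogeneous space $V$. The group $A_0(X)$ has finite exponent \cite[Proposition 11]{CT2}, and $A_0(X)/\lambda$ is finite for every prime $\lambda\neq p$ (\cite{SS}, \cite{CT4}). It therefore suffices to show that $\CH_0(X)_{(p)}$ is a finitely generated $\Z_{(p)}$-module.

Let $V''\to V'\to V$ be given by Lemma \ref{finite} followed by the Sylow cover. Choose a smooth projective compactification $X''$ of $V''$ which maps to $X$. Every closed point of $V$ lifts to $V''$ after an extension of degree prime to $p$, so $\CH_0(X'')_{(p)}\to\CH_0(X)_{(p)}$ is surjective. We may thus assume that we are in the situation of Proposition \ref{pgroup}.

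By Propositions \ref{pgroup} and \ref{bounded}, the module $\CH_0(X)_{(p)}$ is generated by the closed points of degree at most some $N$. The field $K$ has finitely many extensions $L$ of degree at most $N$, and each $X(L)$ has finitely many $R$-equivalence classes. So these points have only finitely many classes in $\CH_0(X)$.
\end{proof}

Finally, let $H$ be a linear algebraic $K$-group, not necessarily connected, and let $W$ be a generically free representation of $H$. By the no-name lemma, $W/H$ is stably birational to $GL_n/H$ for any embedding $H\subseteq GL_n$. Since $\CH_0$ is a stable birational invariant, we get the following.

\begin{corollary}
If $X$ is a smooth projective model of $K(W)^H$, then $A_0(X)$ is finite. In particular this holds for every faithful representation of every finite group.
\end{corollary}

\end{document}
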